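\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfn}{\mathfrak{n}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Linear Syzygies of the Veronese Ideal]{Linear Syzygies of the Veronese
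Ideal and the Veronese Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ideal of the $d$-th Veronese embedding of projective space is a lattice
ideal whose minimal free resolution is unknown. Green proved in 1984 that the
resolution is linear for $d$ steps, and Bruns, Conca, and R\"omer raised this to
$d+1$. Ottaviani and Paoletti conjectured that the true number is $3d-3$ for
$d\ge 3$. We prove, in characteristic zero and in every dimension, that the
resolution is linear for $\min\{2d+2,\,3d-3\}$ steps. This doubles the known
range and settles the conjecture for $d=5$. We also locate exactly the first
nonlinear syzygy of the Veronese module generated in degree $d-1$. The doubling
extends to Segre--Veronese embeddings and to Veronese subrings of all Koszul
algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a vector space of dimension $n+1$ over a field $\bbK$ of
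characteristic zero, and let $W=S^dV$ be the space of forms of degree $d$. The
polynomial ring $R=\Sym W$ has one variable for each monomial of degree $d$. For
$e\ge 0$, the \textbf{Veronese module} $B_e$ is the graded $R$-module
\[
B_e=\bigoplus_{j\ge 0}S^{e+jd}V,
\]
with the $j$-th summand in degree $j$. We have $B_0=R/I$, where the
\textbf{Veronese ideal} $I$ defines the $d$-th Veronese embedding of $\bbP^n$.
It is the lattice ideal of the lattice of integer relations among the exponent
vectors of degree $d$.

Few lattice ideals have known minimal free resolutions. Manjunath, Schreyer, and
Wilmes \cite{MSW} found them for the Laplacian lattices of graphs, and pointed
to the Veronese embedding as a prominent instance of the general problem. For
the Veronese ideal even the position of the first nonlinear syzygy is open.
Write
\[
K_{p,q}(e)=\Tor^R_p(B_e,\bbK)_{p+q},\qquad K_{p,q}=K_{p,q}(0).
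\]
The embedding has \textbf{property $N_p$} if $K_{i,q}=0$ for all $i\le p$ and
$q\ge 2$. Thus $N_1$ says that $I$ is generated by quadrics, $N_2$ adds that the
relations among them are generated by linear ones, and so on.

Green \cite{Gr2} proved $N_d$. For $n\ge2$ and $d\ge3$, Ottaviani and Paoletti
\cite{OP} showed that $N_{3d-2}$ fails, and conjectured that $N_{3d-3}$ holds.
Their conjecture is true for $n=2$ by work of Green and Birkenhake (see
\cite{OP}). Vu proved it for $d=3$ \cite{Vu} and treats $d=4$ in his thesis
\cite{VuT}. The best bound in the literature for all $n$ and $d$ is $N_{d+1}$,
due to Bruns, Conca, and R\"omer \cite{BCR1}. In \cite{BCR2} they reduced
property $N_{2d}$ to the vanishing of certain products in Koszul homology, and
left it open. Our main result goes beyond this.

\begin{theorem}[Linear Syzygies of the Veronese Ideal]\label{thm:main}
For all $n\ge1$ and $d\ge3$, the $d$-th Veronese embedding of $\bbP^n$ has
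property $N_p$ for
\[
p\le \min\{2d+2,\ 3d-3\}.
\]
In particular, the Ottaviani--Paoletti conjecture holds for $d\le5$.
\end{theorem}

All but the last two steps come from a statement about modules.

\begin{theorem}[Linear Syzygies of the Veronese Modules]\label{thm:modules}
Let $e\ge\max\{1,d-1\}$. Then $K_{p,q}(e)=0$ for all $p\le 2e$ and $q\ge1$. For
$e=d-1$ this is sharp: if $n,d\ge2$, then $K_{2d-1,1}(d-1)\ne0$.
\end{theorem}

We make three comments. First, Green's theorem gives this vanishing for $p\le e$,
which is sharp for $e\le d-2$ already on $\bbP^1$. So the first nonlinear syzygy
of $B_e$ moves forward by one step at a time until $e=d-2$, and then jumps by
$d$. Second, Theorem~\ref{thm:modules} doubles Green's bound in every row of the
Betti table: $K_{p,q}=0$ for $q\ge2$ and $p\le 2(q-1)d$. Third, the
characteristic matters. In characteristic three, Theorem~\ref{thm:modules} is
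false for $d=2$, $e=1$ \cite[Remark 3.8]{BCR1}.

We do not prove the conjecture in the remaining range $2d+3\le p\le 3d-3$.

\subsubsection*{Overview of the proofs.}
We adjoin $e$ new variables to $V$ and consider the derivations that turn new
variables into old ones. One isotypic component of their Koszul complex is a
complex $\mcL(e)$ of free $R$-modules whose $p$-th term is generated in degrees
at most $p$ (Section~\ref{sec:complex}). Kostant's theorem shows that
$H_0(\mcL(e))=B_e$ and that all other homology lies in homological degrees
$e,2e,3e,\dots$. This already gives Green's bound. The main point is that the
homology in degree $e$ disappears when $e\ge d-1$, because there are only $d$
binary monomials of degree $d-1$ (Section~\ref{sec:exact}). The next syzygies
are governed by the homology in degree $2e$, which restricts the Young diagrams
they can involve. For two further steps we exclude these diagrams by
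interpolation at general points of the plane (Section~\ref{sec:next}).
Section~\ref{sec:other} treats other varieties.

\subsubsection*{Related results.}
Ein and Lazarsfeld \cite{EL} conjectured the exact nonvanishing range of each
$K_{p,q}$; see also \cite{EEL}. Park \cite{Park} proved vanishing for $p$ up to
a multiple of $d^{q-1}$ when $n$ is fixed and $d$ is large, and Kemeny
\cite{Kem} treated the rows $q=1$ and $q=n$. For $d=2$ the entire resolution is
known \cite{JPW}. Complexes with homology spaced like that of $\mcL(e)$ occur in
the study of Littlewood complexes \cite{SSW} and of determinantal thickenings
\cite{RW}. The interpolation in Section~\ref{sec:next} extends the proof of
Green's vanishing theorem \cite[Theorem 3.a.1]{Gr1}, which underlies the case
$n=2$.

\section{Preliminaries}\label{sec:prelim}

Betti numbers of $B_e$ depend only on the characteristic of the field, so from
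now on $\bbK=\bbC$. For $q\ge1$, the space $K_{p,q}(e)$ is the middle homology
of the Koszul complex
\begin{equation}\label{eq:koszul}
\Lambda^{p+1}W\otimes S^{e+(q-1)d}V\to\Lambda^{p}W\otimes S^{e+qd}V\to
\Lambda^{p-1}W\otimes S^{e+(q+1)d}V.
\end{equation}
In particular
\begin{equation}\label{eq:shift}
K_{p,q}(e)=K_{p,1}(e+(q-1)d)\qquad(q\ge1).
\end{equation}

We write $\bS_\lambda$ for the Schur functor of a partition $\lambda$, and
$\lambda'$ for the conjugate partition. The terms of \eqref{eq:koszul} are
polynomial functors of $V$ and the maps are natural. Hence $K_{p,q}(e)$ is a
direct sum of Schur functors, with multiplicities independent of $V$. To prove
that it vanishes we may take $\dim V$ as large as we like. The same remark about
multiplicities applies to the functor $\Sym S^d$.

Our main tool is the following case of Kostant's theorem \cite{Kos}. Let $E$ be
a vector space of dimension $e$, and regard $\mfn=\Hom(E,V)$ as an abelian Lie
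subalgebra of $\mathfrak{gl}(E\oplus V)$.

\begin{theorem}[Kostant]\label{thm:kostant}
Let $\mu$ be a partition with at most $e+n+1$ parts. As a representation of
$\GL(E)\times\GL(V)$, the homology $H_*(\mfn,\bS_\mu(E\oplus V))$ has one
irreducible summand for each splitting
\[
\{1,\dots,e+n+1\}=\{i_1<\dots<i_e\}\sqcup\{j_1<\dots<j_{n+1}\}.
\]
This summand lies in homological degree $\sum_a(i_a-a)$. Its highest weights for
$\GL(E)$ and $\GL(V)$ are
\[
(\mu_{i_a}-i_a+a)_{1\le a\le e}\qquad\text{and}\qquad
(\mu_{j_b}-j_b+e+b)_{1\le b\le n+1}.
\]
\end{theorem}

We also use duality in three variables. Put $T=\bbC[x,y,z]$ and
$h_k=\dim T_k$. For $d\ge3$ we have
\begin{equation}\label{eq:h}
h_d-h_{d-3}=3d,\qquad h_{d-1}-h_{d-3}=2d-1,\qquad h_{d-1}-h_{d-2}=d.
\end{equation}

\begin{lemma}\label{lem:duality}
Let $\mcK$ be a bounded complex of finitely generated graded free $T$-modules
with homology of finite length. Then $H_p(\mcK)_k$ is dual to
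$H^{p+3}(\Hom_T(\mcK,T))_{-k-3}$.
\end{lemma}
\begin{proof}
If $M$ has finite length, then $\Ext^i_T(M,T)=0$ for $i\neq3$, and
$\Ext^3_T(M,T)_{-k-3}$ is dual to $M_k$. So the spectral sequence with terms
$\Ext^i_T(H_p(\mcK),T)$ degenerates and gives the claim.
\end{proof}

\section{A complex for the Veronese module $B_e$}\label{sec:complex}

Fix $e\ge1$, and let $E$ and $\mfn$ be as above. Consider the polynomial ring
\[
A=\Sym\bigl(S^d(E\oplus V)\bigr),
\]
with $S^d(E\oplus V)$ in degree one. It contains $R$. The Lie algebra $\mfn$
acts on $A$ by derivations that preserve the degree and kill $R$. The homology
$H_*(\mfn,A)$ is therefore computed by a complex $\Lambda^\bullet\mfn\otimes A$
of graded $R$-modules, with differential
\[
X_1\wedge\dots\wedge X_k\otimes a\ \longmapsto\ \sum_i(-1)^{i-1}
X_1\wedge\dots\widehat{X_i}\dots\wedge X_k\otimes X_ia.
\]
The differential commutes with $\GL(E)\times\GL(V)$.

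\begin{definition}{\rm({\bf The Complex $\mcL(e)$})}
Let $\mcL(e)$ be the complex of graded $R$-modules with terms
\[
L_p=\bigl(\Lambda^{e+p}\mfn\otimes A\otimes\det E\bigr)^{\GL(E)}
\]
and the induced differential.
\end{definition}

\begin{lemma}\label{lem:free}
We have $L_p=0$ for $p<0$, and $L_0=S^eV\otimes R$. Each $L_p$ is a finitely
generated free $R$-module whose generators have degree at most $p$.
\end{lemma}
\begin{proof}
Write $A=R\otimes A'$, where
$A'=\Sym\bigl(\bigoplus_{a\ge1}S^aE\otimes S^{d-a}V\bigr)$. The scalars of
$\GL(E)$ act on $\Lambda^{e+p}\mfn\otimes\det E$ with weight $-p$. Hence
\[
L_p=R\otimes\bigl(\Lambda^{e+p}\mfn\otimes A'_{(p)}\otimes\det E\bigr)^{\GL(E)},
\]
where $A'_{(p)}$ is the part of $A'$ of weight $p$. Every variable of $A'$ has
positive weight, so $A'_{(p)}$ is finite-dimensional and lies in degrees at most
$p$. It is zero for $p<0$. Finally, the Cauchy formula
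$\Lambda^k(V\otimes E^*)=\bigoplus_{|\nu|=k}\bS_\nu V\otimes\bS_{\nu'}E^*$ gives
\begin{equation}\label{eq:terms}
L_p=\bigoplus_{|\lambda|=p,\ \lambda_1\le e}
R\otimes\bS_{(e,\lambda)}V\otimes\Hom_{\GL(E)}(\bS_{\lambda'}E,A'),
\end{equation}
and for $p=0$ this is $R\otimes S^eV$.
\end{proof}

\begin{example}
Let $e=1$ and $E=\bbC t$. Write $[m]$ for the variable of $A$ given by a form
$m$. Then $L_1=R(-1)\otimes\Lambda^2V\otimes S^{d-1}V$, and the first
differential
\[
u\wedge v\otimes[tg]\ \longmapsto\ v\otimes[ug]-u\otimes[vg]
\]
is the usual binomial presentation of $B_1$. \qed
\end{example}

\begin{example}
Let $n=2$, $d=3$, and $e=2$. By \eqref{eq:terms}, the numbers of generators are
as follows.
\[
\begin{array}{c|ccccc}
\text{degree}&L_0&L_1&L_2&L_3&L_4\\ \hline
0&6&&&&\\
1&&48&9&&\\
2&&&153&54&6\\
3&&&&210&63\\
4&&&&&105
\end{array}
\]
The complex is not minimal. Up to sign, the alternating sums along the rows are
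$6,39,105,147,105$, which are the first five Betti numbers of $B_2$. \qed
\end{example}

The usefulness of $\mcL(e)$ comes from the following result, which we prove in
the next section.

\begin{theorem}\label{thm:homology}
The homology of $\mcL(e)$ has the following properties.
\begin{enumerate}
\item $H_0(\mcL(e))=B_e$.
\item $H_p(\mcL(e))=0$ unless $e$ divides $p$.
\item If $e\ge d-1$, then $H_e(\mcL(e))=0$.
\item If $\bS_\lambda V$ occurs in $H_{2e}(\mcL(e))$, then $\lambda_3\ge e+2$
and $\lambda_4\le2$.
\end{enumerate}
\end{theorem}

\section{Exactness of $\mcL(e)$}\label{sec:exact}

We first express the homology of $\mcL(e)$ through the Schur functors that occur
in $\Sym S^d$. Their multiplicities are unknown in general, but we only need to
show that one family does not occur.

\subsection{Reduction to a Plethysm}

\begin{definition}{\rm({\bf Type of a Partition})}
For $s\ge0$, a partition $\mu$ has \textbf{type $s$} if
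$\mu_{s+2}=\mu_{s+3}=\dots=\mu_{s+e+1}=s$. In this case we put
\[
\tilde\mu=(\mu_1+e,\dots,\mu_{s+1}+e,\ \mu_{s+e+2},\ \mu_{s+e+3},\dots).
\]
\end{definition}

\begin{lemma}\label{lem:reduction}
Let $m_\mu$ be the multiplicity of $\bS_\mu$ in $\Sym S^d$. Then
$H_p(\mcL(e))=0$ unless $p=se$ with $s\ge0$, and
\[
H_{se}(\mcL(e))_j\cong\bigoplus_\mu(\bS_{\tilde\mu}V)^{\oplus m_\mu},
\]
where $\mu$ runs over the partitions of $jd$ of type $s$.
\end{lemma}
\begin{proof}
Taking $\GL(E)$-invariants is exact. So $H_p(\mcL(e))$ is the part of
$H_{e+p}(\mfn,A)$ of highest weight $(-1,\dots,-1)$ for $\GL(E)$. We decompose
$A$ under $\GL(E\oplus V)$ and apply Theorem~\ref{thm:kostant} to each summand
$\bS_\mu(E\oplus V)$. A splitting contributes exactly when
\[
\mu_{i_a}-i_a=-1-a\qquad(a=1,\dots,e).
\]
The sequence $\mu_i-i$ is strictly decreasing, and the required values are
consecutive. Hence the $i_a$ are consecutive, say $i_a=s+1+a$. The condition
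then reads $\mu_{s+1+a}=s$, so $s\ge0$ and $\mu$ has type $s$. The homological
degree is $(s+1)e$, which gives $p=se$. The highest weight for $\GL(V)$ is
$\tilde\mu$. If a partition $\mu$ of type $s$ has more than $e+n+1$ parts, then
$\bS_{\tilde\mu}V=0$, so it contributes to neither side.
\end{proof}

\subsection{Partitions of Type One}

\begin{lemma}\label{lem:hook}
If $\bS_\mu$ occurs in $\Sym S^d$ and $\mu_3\le1$, then $\mu$ has at most $d$
parts.
\end{lemma}
\begin{proof}
Suppose that $\mu$ has $\ell>d$ parts. Let $U$ have basis $u_1,u_2$ and let $U'$
have basis $y_1,\dots,y_\ell$. Deleting the first column of $\mu$ leaves a
partition $\alpha$ with at most two parts. By Pieri's rule,
$\bS_\mu(U\oplus U')$ contains $\bS_\alpha U\otimes\Lambda^\ell U'\neq0$. So the
sign representation of the symmetric group on $y_1,\dots,y_\ell$ occurs in the
subspace of $\Sym S^d(U\oplus U')$ that is linear in each $y_i$.

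This subspace has a basis of products of monomials of degree $d$, in which each
$y_i$ appears once. We claim that every such product is fixed by a
transposition. This is clear if two of the $y_i$ lie in the same factor.
Otherwise each $y_i$ lies in its own factor $y_im_i$, where $m_i$ is a monomial
of degree $d-1$ in $u_1,u_2$. There are only $d$ such monomials, so $m_i=m_k$
for some $i\neq k$, and the claim follows. The antisymmetrizer therefore kills
every basis element, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Part (2) is contained in Lemma~\ref{lem:reduction}. A partition of type one has
$\mu_3=1$ and at least $e+2$ parts. If $e\ge d-1$, Lemma~\ref{lem:hook} gives
$m_\mu=0$, which proves (3). A partition of type two has $\mu_3\ge2$ and
$\mu_{e+4}\le2$, which proves (4).

The only partition of $jd$ of type zero is $(jd)$, and $m_{(jd)}=1$. Hence
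$H_0(\mcL(e))_j\cong S^{e+jd}V$. This representation occurs exactly once in
$(L_0)_j=S^eV\otimes R_j$. So the surjection $L_0\to H_0(\mcL(e))$ has the same
kernel as the multiplication map $L_0\to B_e$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
By Theorem~\ref{thm:homology}, the sequence
\[
L_{2e}\to L_{2e-1}\to\dots\to L_0\to B_e\to0
\]
is exact, so it extends to a free resolution. For $p\le2e$, it follows that
$\Tor_p^R(B_e,\bbC)$ is a subquotient of $L_p\otimes_R\bbC$. By
Lemma~\ref{lem:free} it vanishes in degrees greater than $p$.

For sharpness we use the construction of \cite[Theorem 4.7]{BCR1}, with a conic
in place of a cubic. It suffices to take $V=T_1$. The dual of the Koszul complex
$\Lambda^\bullet T_d\otimes T$ is $\Lambda^\bullet T_d^*\otimes T$, and its
differential is multiplication by the identity tensor $F\in T_d^*\otimes T_d$.
By Lemma~\ref{lem:duality}, $K_{2d-1,1}(d-1)$ is dual to the cohomology at
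$\Lambda^{2d+2}T_d^*\otimes T_{d-2}$. There are no coboundaries here, since
$T_{-2}=0$. Choose $0\neq g\in T_2$, and choose $w_1,\dots,w_{2d+1}$ spanning a
complement of $gT_{d-2}$ in $T_d$. Then $F=g\gamma+\sum c_kw_k$, where
$\gamma\in T_d^*\otimes T_{d-2}$, and the $c_k$ together with the coefficients
of $\gamma$ form a basis of $T_d^*$. As $\gamma^2=0$, the nonzero element
$c_1\cdots c_{2d+1}\gamma$ is killed by $F$.
\end{proof}

\section{The syzygies beyond step $2d$}\label{sec:next}

In this section $d\ge3$, $e=d$, and $\dim V$ is large. Put
$G=H_{2d}(\mcL(d))$, and abbreviate $\Tor_i^R(M,\bbC)$ to $\Tor_i(M)$. In
Subsection~\ref{sub:shapes} we show that the diagrams in $K_{2d+1,2}$ and
$K_{2d+2,2}$ have a short fourth row. In Subsections~\ref{sub:points}
and~\ref{sub:exclude} we show that such diagrams do not occur before step
$3d-2$.

\subsection{Bounding the Fourth Row}\label{sub:shapes}

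\begin{lemma}\label{lem:G}
For $0\le i\le d-1$ there is an equivariant injection
\[
K_{2d+1+i,\,2}\longrightarrow\Tor_i(G)_{2d+2+i}.
\]
For $i=0$ it is an isomorphism.
\end{lemma}
\begin{proof}
Let $Z$ and $Z'$ be the cycles and the boundaries in $L_{2d}$, so that $G=Z/Z'$.
The sequence $0\to Z\to L_{2d}\to\dots\to L_0\to B_d\to0$ is exact, and $L_{2d}$
is generated in degrees at most $2d$. By \eqref{eq:shift} and dimension
shifting,
\[
K_{2d+1+i,\,2}=\Tor_{2d+1+i}(B_d)_{2d+2+i}=\Tor_i(Z)_{2d+2+i}.
\]
By Theorem~\ref{thm:homology}(2), the sequence
$L_{3d}\to\dots\to L_{2d+1}\to Z'\to0$ is also exact. So $\Tor_i(Z')$ vanishes
in degree $2d+2+i$. Now use the long exact sequence of $0\to Z'\to Z\to G\to0$.
\end{proof}

\begin{proposition}\label{prop:shapes}
\begin{enumerate}
\item If $\bS_\nu$ occurs in $K_{2d+1,2}$, then $\nu_4\le2$.
\item If $K_{2d+1,2}=0$ and $\bS_\nu$ occurs in $K_{2d+2,2}$, then $\nu_4\le4$
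and $\nu_5\le2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:G} and Theorem~\ref{thm:homology}(4).

In part (2), Lemma~\ref{lem:G} shows that $G_{2d+2}=W\cdot G_{2d+1}$, and that
$\bS_\nu V$ occurs in the cokernel of the Koszul map
\[
G_{2d+1}\otimes\Lambda^2W\to G_{2d+2}\otimes W.
\]
Pieri's rule and Theorem~\ref{thm:homology}(4) give $\nu_5\le2$ and
$\nu_4\le d+2$. Moreover, $G_{2d+1}\otimes W\otimes W$ surjects onto the
cokernel. So there are a summand $\bS_\lambda V$ of $G_{2d+1}$ and a nonzero
equivariant map
\[
\varphi\colon\bS_\lambda V\otimes W\otimes W\to\bS_\nu V
\]
with two properties. It is symmetric in the two copies of $W$. And it kills
$\bS_\kappa V\otimes W$ whenever $\bS_\kappa V\subset\bS_\lambda V\otimes W$ has
$\kappa_4\ge3$. Note that $\lambda_3\ge d+2\ge\nu_4$.

Fix a basis $x_1,x_2,\dots$ of $V$, and define the \emph{height} of a weight
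$\kappa$ by $\hgt\kappa=\kappa_4+\kappa_5+\cdots$. Put
$\beta=\hgt\nu-\hgt\lambda$. Let $\mcH$ be the space of highest weight vectors
of weight $\nu$ in $\bS_\lambda V\otimes W\otimes W$. We decompose $\mcH$ in two
ways.

First, $\mcH=\bigoplus_\kappa\mcH_\kappa$, where $\mcH_\kappa$ lies in
$\bS_\kappa V\otimes W$. Second, call the coefficient in $W\otimes W$ of the
highest weight vector of $\bS_\lambda V$ the \emph{leading coefficient}. By
\cite[Theorem 2.1]{PRV}, taking leading coefficients identifies $\mcH$ with the
space of tensors $t\in W\otimes W$ of weight $\nu-\lambda$ such that
\[
(x_i\,\partial/\partial x_{i+1})^{\lambda_i-\lambda_{i+1}+1}\,t=0
\quad\text{for all }i.
\]
The condition for $i=3$ is vacuous, because $t$ has degree
$\nu_4-\lambda_4\le\lambda_3-\lambda_4$ in $x_4$. The other operators preserve
the height of each tensor factor. Hence $\mcH=\bigoplus_b\mcH^b$, where $b$ is
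the height of the first factor of $t$. Exchanging the two copies of $W$ maps
$\mcH^b$ onto $\mcH^{\beta-b}$.

We claim that
\begin{equation}\label{eq:triangular}
\mcH^b\subset\bigoplus_{\hgt\kappa-\hgt\lambda\ge b}\mcH_\kappa.
\end{equation}
Let $v=\sum v_\kappa\in\mcH^b$ be nonzero. Among the $\kappa$ with
$v_\kappa\ne0$ and of least height, choose one that is maximal in the dominance
order. It is not a weight of any other $\bS_\tau V$ with $v_\tau\ne0$. So the
component of $v$ of weight $\kappa$ in $\bS_\lambda V\otimes W$ comes from
$v_\kappa$ alone, and equals $u\otimes m$, where $u$ is the highest weight vector
of $\bS_\kappa V$ and $m\neq0$. The leading coefficient of $u$ is a nonzero
element of $W$ of weight $\kappa-\lambda$. Hence $\hgt\kappa-\hgt\lambda=b$,
which proves \eqref{eq:triangular}.

Suppose now that $\nu_4\ge5$, and put $c=\min\{2,\beta-3\}$. If
$\varphi(\mcH_\kappa)\ne0$, then $\kappa_4\le2$. The horizontal strip
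$\kappa/\lambda$ then has at most two boxes below the third row, while
$\nu/\kappa$ has at least three. So $\hgt\kappa-\hgt\lambda\le c$. By
\eqref{eq:triangular}, $\varphi$ kills $\mcH^b$ for $b>c$. By symmetry it also
kills $\mcH^b$ for $b<\beta-c$. Since $\beta-c\ge3>c$, it kills all of $\mcH$.
This contradicts $\varphi\neq0$.
\end{proof}

\subsection{Interpolation at General Points}\label{sub:points}

We introduce four generic ternary forms. The forms $F$ and $H$ have degrees $d$
and $d-1$, and their coefficients are the generators of the exterior algebra
$\Lambda(T_d^*\oplus T_{d-1}^*)$. The forms $f_1$ and $f_2$ have degree $d-1$,
and their coefficients are the variables of a polynomial ring $\bbC[f]$. The
element $f_1$ of $\bbC[f]\otimes T$ is irreducible and does not divide $f_2$. So
\[
\mcO=(\bbC[f]\otimes T)/(f_1,f_2)
\]
is a complete intersection. Let $\mcO_k$ be its part of degree $k$ in $x,y,z$.
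For $k\le d-2$ we have $\mcO_k=\bbC[f]\otimes T_k$.

Call a set $\Gamma$ of $h_d$ points of $\bbC^3$ \emph{general} if, for every
$k\le d$, any $h_k$ of its points impose independent conditions on $T_k$. This
is a nonempty open condition.

\begin{lemma}\label{lem:dense}
The pairs in $T_{d-1}\times T_{d-1}$ that vanish on $h_{d-1}-2$ points of some
general set are Zariski dense.
\end{lemma}
\begin{proof}
Consider the tuples $Y$ of $h_{d-1}-2$ points that impose independent conditions
on $T_{d-1}$. They form an irreducible variety, and the pairs vanishing on $Y$
form a vector bundle over it. A general pair generates the ideal of a reduced
finite subset of $\bbP^2$. That subset imposes $h_{d-1}-2$ conditions on
$T_{d-1}$, so it contains such a tuple $Y$. Thus the bundle dominates
$T_{d-1}\times T_{d-1}$. So does its restriction to the dense open set of tuples
that extend to a general set.
\end{proof}

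\begin{lemma}\label{lem:points}
Let $w\le d-3$ and $j+w+a\le3d$. Suppose that
\[
\eta\in\Lambda^jT_d^*\otimes\Lambda^wT_{d-1}^*\otimes\bbC[f]_a\otimes T_{d-3}
\]
and that $F\eta$ lies in the ideal $(H,f_1,f_2)$. Then $\eta=0$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be any general set. The values $F(P)$, for $P\in\Gamma$, form a
basis of $T_d^*$. Expand $\eta=\sum_J\bigl(\prod_{P\in J}F(P)\bigr)\eta_J$ over
the $j$-element subsets $J$ of $\Gamma$. Evaluate $F\eta$ at $P$ and take the
coefficient of the basis element indexed by $J\cup\{P\}$. This gives
\begin{equation}\label{eq:ideal}
\eta_J(P)\in\bigl(H(P),f_1(P),f_2(P)\bigr)\qquad\text{for all }
P\in\Gamma\setminus J.
\end{equation}

Suppose first that $w+a\le2d-1$, and fix $J$. By \eqref{eq:h} we can choose
$X\subset\Gamma\setminus J$ with $|X|=h_{d-3}+w+a\le h_{d-1}$. The elements
$H(P),f_1(P),f_2(P)$, for $P\in X$, extend to a system of free generators of
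$\Lambda T_{d-1}^*\otimes\bbC[f]$. A monomial of degree $w+a$ in these
generators involves at most $w+a$ points of $X$. By \eqref{eq:ideal}, its
coefficient in $\eta_J$ is a form of degree $d-3$ that vanishes at all other
points of $X$. There are at least $h_{d-3}$ of them, so the coefficient is zero.
Hence $\eta_J=0$.

Suppose next that $w+a\ge2d$. Then $j\le d$, so $j+w\le2d-3$. Choose
$Y\subset\Gamma$ with $|Y|=h_{d-1}-2$, and specialize $f_1,f_2$ to forms
vanishing on $Y$. Then $\eta_J(P)\in(H(P))$ for $P\in Y\setminus J$. Extend the
$H(P)$, for $P\in Y$, to a basis of $T_{d-1}^*$. As before, each coefficient of
$\eta_J$ vanishes at $|Y|-j-w\ge h_{d-3}$ points or more, and so is zero. Thus
$\eta$ vanishes under every such specialization, and $\eta=0$ by
Lemma~\ref{lem:dense}.
\end{proof}

\begin{lemma}\label{lem:H}
Multiplication by $H$ is injective on $\mcO$ and on
$T_{d-1}^*\otimes\mcO_{d-2}$.
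\end{lemma}
\begin{proof}
An element of $\mcO$ killed by $H$ is killed by $T_{d-1}$. The associated primes
of $\mcO$ have codimension two, so none contains $(x,y,z)$. This proves the
first claim.

Let $\omega\in T_{d-1}^*\otimes\mcO_{d-2}$ satisfy $H\omega=0$. Specialize
$f_1,f_2$ to forms vanishing on a set $Y$ as above. For $P\in Y$, the value
$\omega(P)$ is then a multiple of $H(P)$. Expand $\omega$ in a basis of
$T_{d-1}^*$ containing these $H(P)$. Each coefficient is a form of degree $d-2$
that vanishes at all but at most one point of $Y$. Since
$h_{d-1}-3\ge h_{d-2}$, it is zero. Now apply Lemma~\ref{lem:dense}.
\end{proof}

\subsection{Excluding a Short Fourth Row}\label{sub:exclude}

In characteristic zero, polynomial functors and natural maps between them can be
evaluated on $\mathbb{Z}/2$-graded vector spaces by the sign rule, and this
evaluation is exact. On a space of even dimension $k$ and odd dimension $\ell$,
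the functor $\bS_\kappa$ is nonzero exactly when $\kappa_{k+1}\le\ell$
\cite{BR}. This lets us detect diagrams with many rows using few variables.

\begin{proposition}\label{prop:exclude}
Let $p\le3d-3$. If $\nu_5\le2$ and $\nu_4\le\min\{4,d-1\}$, then $\bS_\nu$ does
not occur in $K_{p,2}$.
\end{proposition}
\begin{proof}
Let $U$ have an even basis $x,y,z,r$ and an odd basis $\theta_1,\theta_2$. Then
$\Sym U=T[r]\otimes\Lambda(\theta_1,\theta_2)$. Put $w=\max\{\nu_4-2,0\}$.
Removing $w$ boxes from the fourth row of $\nu$ gives a partition $\kappa$ with
$\kappa_4\le2$. By Pieri's rule, the part of $\bS_\nu U$ of degree $w$ in $r$
contains $\bS_\kappa\langle x,y,z,\theta_1,\theta_2\rangle\ne0$. So it suffices
to show that $K_{p,2}$, evaluated on $U$, vanishes in each $r$-degree
$w\le\min\{2,d-3\}$.

\emph{Step 1: a smaller Koszul complex.} Write $S^dU=W'\oplus W''$, where
\[
W'=T_d\oplus rT_{d-1}\oplus\theta_1T_{d-1}\oplus\theta_2T_{d-1}
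\]
and $W''$ is spanned by the remaining monomials. Filter the Koszul complex by
the number of factors from $W''$. The graded pieces are
$\Lambda^iW''\otimes\mcK$, shifted by $i$, where
$\mcK=\Lambda^\bullet W'\otimes\Sym U$. Exterior powers are taken in the graded
sense. It therefore suffices to show that $\mcK$ is exact at
$\Lambda^pW'\otimes S^{2d}U$ in $r$-degree $w$, for all $p\le3d-3$ and
$w\le\min\{2,d-3\}$.

\emph{Step 2: duality.} In each fixed degree in $r,\theta_1,\theta_2$, the
complex $\mcK$ is a bounded complex of finitely generated free $T$-modules. Its
homology is killed by $T_d$, so Lemma~\ref{lem:duality} applies. Identify the
dual of $\bbC[r]$ with the module $\bbC[r^{-1}]$, in which $r\cdot1=0$. Identify
$\Lambda(\theta_1,\theta_2)$ with its own dual, so that $\theta_1\theta_2$ is
dual to $1$. Up to signs that play no role below, the dual complex is
\[
\Lambda(T_d^*\oplus T_{d-1}^*)\otimes\bbC[f]\otimes T\otimes
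\Lambda(\theta_1,\theta_2)\otimes\bbC[r^{-1}],
\]
with differential given by multiplication by
\[
F+rH+\theta_1f_1+\theta_2f_2.
\]
The cohomological degree is the total degree in the coefficients of the four
forms. We need the cohomology in cohomological degree $p+3$ and internal degree
$-(p+2)d-3$. There the coefficient of $\theta_1\theta_2r^{-s}$ has degree
$d-3+s$ in $x,y,z$.

Multiplication by $\theta_1f_1+\theta_2f_2$ is the Koszul differential of the
regular sequence $f_1,f_2$. Taking the coefficient of $\theta_1\theta_2$ modulo
$(f_1,f_2)$ is therefore a quasi-isomorphism onto the complex
\[
\Lambda(T_d^*\oplus T_{d-1}^*)\otimes\mcO\otimes\bbC[r^{-1}]
\]
with differential $F+rH$.

\emph{Step 3: there are no cocycles.} As $w\le2$, a cocycle in the relevant
degree has the form $\omega_0+r^{-1}\omega_1+r^{-2}\omega_2$, with
\[
\omega_s\in\Lambda T_d^*\otimes\Lambda^{w-s}T_{d-1}^*\otimes\mcO_{d-3+s}
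\]
of cohomological degree $p+3\le3d$. It satisfies
\[
F\omega_0+H\omega_1=0,\qquad F\omega_1+H\omega_2=0.
\]
The first equation and Lemma~\ref{lem:points}, applied to each homogeneous
component of $\omega_0$, give $\omega_0=0$. Then $H\omega_1=0$, so $\omega_1=0$
by Lemma~\ref{lem:H}. Finally $H\omega_2=0$, so $\omega_2=0$ by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:shift} and Theorem~\ref{thm:modules}, $K_{p,2}=0$ for $p\le2d$, and
$K_{p,q}=0$ for $q\ge3$ and $p\le4d$. This finishes the case $d=3$. For $d\ge4$
we have $2d+1\le3d-3$, so $K_{2d+1,2}=0$ by Propositions~\ref{prop:shapes}(1)
and~\ref{prop:exclude}. For $d\ge5$ we have $2d+2\le3d-3$ and $4\le d-1$, so
$K_{2d+2,2}=0$ by Propositions~\ref{prop:shapes}(2) and~\ref{prop:exclude}.
\end{proof}

\section{Other varieties and matching complexes}\label{sec:other}

Property $N_p$ is defined in the same way for any standard graded algebra.
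Theorem~\ref{thm:main} passes from projective space to every projective scheme.

\begin{corollary}
Let $D=(\Sym V)/J$ be a standard graded algebra and let $d\ge3$. Suppose that
$D$ is Koszul, or that $J$ has a Gr\"obner basis in degrees at most $d$. Then
the Veronese subring $\bigoplus_jD_{jd}$ has property $N_p$ for
$p\le\min\{2d+2,3d-3\}$.
\end{corollary}
\begin{proof}
Under either hypothesis, the $d$-th Veronese subring of $D$ has $N_p$ whenever
that of $\Sym V$ does \cite[Introduction and Theorem 5.2]{BCR1}.
\end{proof}

For products of projective spaces, the bound of \cite[Theorem 4.7]{BCR2} is
$\min_id_i+1$. Our construction applies there as well.

\begin{theorem}
The embedding of $\bbP^{n_1}\times\dots\times\bbP^{n_k}$ by
$\mcO(d_1,\dots,d_k)$, with all $d_i\ge1$, has property $N_p$ for
$p\le2\min_id_i$.
\end{theorem}
\begin{proof}
Take $V_i$ of dimension $n_i+1$ and $E_i$ of dimension $d_i$. Put
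\[
R=\Sym\bigotimes_iS^{d_i}V_i,\quad
A=\Sym\bigotimes_iS^{d_i}(E_i\oplus V_i),\quad
\mfn=\bigoplus_i\Hom(E_i,V_i).
\]
Let $L_p$ consist of the $\prod\GL(E_i)$-invariants in
$\Lambda^{p+\sum d_i}\mfn\otimes A\otimes\bigotimes\det E_i$. As in
Lemma~\ref{lem:free}, it is free over $R$ and generated in degrees at most $p$.
By the K\"unneth formula and the proof of Lemma~\ref{lem:reduction}, a summand
$\bigotimes\bS_{\mu^i}(E_i\oplus V_i)$ of $A$ contributes to the homology only
if each $\mu^i$ has some type $s_i$ with respect to $e=d_i$. It then contributes
in degree $\sum s_id_i$.

The summands with all $s_i=0$ give
$H_0=\bigoplus_{j\ge1}\bigotimes_iS^{jd_i}V_i$, as in the proof of
Theorem~\ref{thm:homology}(1). Suppose that $s_i=1$ and all other types are
zero. The other partitions then have one row, so the summand survives when the
other spaces $E_l\oplus V_l$ are replaced by lines. Hence $\bS_{\mu^i}$ occurs
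in $\Sym S^{d_i}$, contrary to Lemma~\ref{lem:hook}. So there is no homology in
degrees $0<p<2\min_id_i$. It follows that $\Tor_p^R(H_0,\bbC)$ lies in degrees
at most $p$ for $p\le2\min_id_i$. The analogue of \eqref{eq:shift} finishes the
proof.
\end{proof}

The multigraded Betti numbers of a lattice ideal are homology ranks of
simplicial complexes. For the Veronese modules, the squarefree multidegrees give
the \emph{hypergraph matching complex} $M_d(N)$. Its faces are the families of
pairwise disjoint $d$-element subsets of $\{1,\dots,N\}$. Athanasiadis
\cite{Ath} proved that $\tilde H_{p-1}(M_d(N))=0$ for $N\ge(p+1)d+p$.

\begin{corollary}
Let $d\ge2$. If $N\ge(p+1)d+\max\{d-1,p/2\}$, then
$\tilde H_{p-1}(M_d(N);\mathbb{Q})=0$.
\end{corollary}
\begin{proof}
Take $\dim V=N$. The part of $\Lambda^\bullet W\otimes\Sym V$ of weight
$(1,\dots,1)$ is the augmented chain complex of $M_d(N)$. So
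$\tilde H_{p-1}(M_d(N);\bbC)$ is a weight space of $K_{p,1}(N-(p+1)d)$, and
Theorem~\ref{thm:modules} applies.
\end{proof}

\section{Conclusion}

The complex $\mcL(d)$ gives an explicit, though nonminimal, resolution of $B_d$
for $2d$ steps. By Lemma~\ref{lem:G}, the rest of the Ottaviani--Paoletti
conjecture would follow from the vanishing of $\Tor_i(G)_{2d+2+i}$ for
$2\le i\le d-4$. Every diagram in the module $G$ lies within three rows and two
columns, whatever the dimension of $V$. The interpolation argument already
reaches the conjectured bound $3d-3$ for diagrams close to this hook. What is
missing is an analogue of Proposition~\ref{prop:shapes} for $i\ge2$, showing
that the first nonlinear syzygy must have such a diagram.

\end{document}
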